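# The exact stability criterion for quasilinear hyperbolic systems under boundary feedback and integral action

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study one-dimensional quasilinear hyperbolic balance laws coupled to a finite-dimensional boundary controller. For every genuinely nonlinear system and almost every boundary reflection matrix, we compute the exact exponential rate of small solutions in $W^{s,p}$, for $s\ge2$ and $1<p<\infty$. Exponential stability holds if and only if the linearization is spectrally stable and an explicit matrix $R$ satisfies $\rho_p(R)<1$. Sufficiency needs no genericity. Thus the classical sufficient conditions of Coron–Bastin–d'Andréa-Novel and Coron–Nguyen are also necessary, and robust linear stability does not imply $H^2$ stability. We also show that linear stability always implies nonlinear stability with a loss of derivatives, and we determine all stabilizing integral gains for $n\times n$ nonlinear plants.

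## 1. Introduction

### 1.1 Previous results

For a real square matrix $M$, put
$$\rho_p(M)=\inf_{D>0\text{ diagonal}}\|DMD^{-1}\|_{\ell^p\to\ell^p},\qquad \rho_0(M)=\max_{\vartheta}\ \operatorname{spr}\big(\operatorname{diag}(e^{i\vartheta_j})M\big),$$
where spr is the spectral radius. Consider $u_t+A(u)u_x=0$ with $u^{\rm in}=G(u^{\rm out})$, and let $K=G'(0)$.

* The linearized system is exponentially stable, robustly with respect to the speeds, if and only if $\rho_0(K)<1$. This is the Hale–Silkowski criterion [5].
* The nonlinear system is exponentially stable in $C^1$ if $\rho_\infty(K)<1$ (Qin, Zhao, Li; see [4]), in $H^2$ if $\rho_2(K)<1$ [2], and in $W^{2,p}$ if $\rho_p(K)<1$ [3]. Sufficient conditions for entropy solutions appear in [11].
* One has $\rho_0=\rho_2$ for $n\le5$, but not for $n\ge6$ [2]. Coron and Nguyen [3] constructed particular systems showing that the threshold $\rho_\infty<1$ cannot be raised in $C^m$.

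To my knowledge, no converse beyond the linear one was known for finite $p$. In particular, it was open whether $\rho_0(K)<1$ suffices in $H^2$.

Terrand-Jeanne, Andrieu, Dos Santos Martins and Xu [1] added integral action to *linear* balance laws that have a diagonal Lyapunov functional. They asked how to remove the conservatism of their gain bound, and left the nonlinear equations for future work. Nonlinear results exist for a scalar transport equation, with optimal gains [7], and for the Saint-Venant equations [8]. In related problems, high-frequency damping estimates have been derived from spectral stability for Riemann shocks [9] and roll waves [10].

### 1.2 Setting

We consider, for $x\in[0,1]$,
$$u_t+A(x,u)u_x=F(x,u),\qquad u^{\rm in}=G(u^{\rm out},z),\qquad \dot z=H(u^{\rm out},z).\tag{1}$$
Here $u\in\mathbb R^n$, and the controller state $z$ is finite-dimensional and may be absent. The maps are smooth, and $F(x,0)$, $G(0,0)$, $H(0,0)$ vanish.

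We assume $A(x,0)=\Lambda(x)=\operatorname{diag}(\lambda_j(x))$, with the $\lambda_j(x)$ nonzero and pairwise distinct. Any smooth, strictly hyperbolic, noncharacteristic steady state can be put in this form. For small $u$ there is a smooth $L(x,u)$ with $L(x,0)=I$ and $LA=\operatorname{diag}(\lambda_j(x,u))L$.

Family $j$ enters at $x_j^{\rm in}$ and exits at $x_j^{\rm out}$. We write $u^{\rm in}=(u_j(x_j^{\rm in}))_j$, and likewise for $u^{\rm out}$. Set $B(x)=\partial_uF(x,0)$, $K=\partial_1G(0,0)$, and
$$\theta_j(x)=\int_{x_j^{\rm in}}^x\frac{dy}{\lambda_j},\qquad \tau_j=\theta_j(x_j^{\rm out}),\qquad E_j(x)=\exp\Big(-\int_x^{x_j^{\rm out}}\frac{B_{jj}}{\lambda_j}\,dy\Big),$$
$$R=\operatorname{diag}\big(E_j(x_j^{\rm in})^{-1}\big)K,\qquad R_\gamma=\operatorname{diag}(e^{-\gamma\tau_j})R.$$
Without source terms, $R=K$. Two numbers govern stability.

* Let $\alpha$ be the supremum of the real parts of the eigenvalues of the linearization of (1).
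* Let $\gamma_p$ be the solution of $\rho_p(R_\gamma)=1$, with $\gamma_p=-\infty$ if $\rho_p(R)=0$.

The inequality $\rho_p(\operatorname{diag}(a_j)M)\le\max|a_j|\,\rho_p(M)$ shows that $\gamma_p$ is well defined and has the sign of $\rho_p(R)-1$.

Fix an integer $s\ge2$ and $1<p<\infty$. For $U=(u,z)$, write $\|U\|_{s,p}=\|u\|_{W^{s,p}}+|z|$, and similarly for other spatial norms. Initial data are smooth and compatible to all orders.

We use the classical existence theorem ([6]; see also [3, Theorem 1]), whose proof by characteristics is unaffected by the ODE.

> **(W)** Given $T>0$ and $r\ge1$, data that are small in $C^r$ have a unique smooth solution on $[0,T]$, and $\|U(t)\|_{C^r}\le C_{T,r}\|U(0)\|_{C^r}$.

System (1) is *exponentially stable in $W^{s,p}$* if there are $C,\nu>0$ such that all data small in this norm have global solutions with $\|U(t)\|_{s,p}\le Ce^{-\nu t}\|U(0)\|_{s,p}$. Define the nonlinear growth bound $\omega_{s,p}$ by
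$$N(T)=\limsup_{\|U(0)\|_{s,p}\to0}\frac{\|U(T)\|_{s,p}}{\|U(0)\|_{s,p}},\qquad \omega_{s,p}=\limsup_{T\to\infty}\frac{\log N(T)}T .$$
Exponential stability is equivalent to $\omega_{s,p}<0$, and $-\omega_{s,p}$ is then the supremum of the admissible $\nu$ (see §3).

Finally, put
$$\kappa_j=\int_{x_j^{\rm in}}^{x_j^{\rm out}}\partial_{u_j}(1/\lambda_j)(x,0)\,E_j(x)\,dx .$$
We call (1) **nondegenerate** if every $\kappa_j\ne0$ and the nonzero entries of $R$ are algebraically independent over $\mathbb Q(\kappa_1,\dots,\kappa_n)$.

Genuine nonlinearity, meaning $\partial_{u_j}\lambda_j(x,0)\neq0$ for all $x$ and $j$, gives $\kappa_j\ne0$. For any prescribed pattern of zero entries, the independence condition excludes only a countable union of proper algebraic sets of matrices $K$. So every genuinely nonlinear system is nondegenerate for almost every $K$, whatever the rest of the controller.

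### 1.3 Results

**Theorem 1.**

(a) *Every system (1) satisfies $\alpha\le\omega_{s,p}\le\max\{\alpha,\gamma_p\}$.*

(b) *Suppose (1) is nondegenerate and $\gamma_p>-\infty$. There is $c>0$ such that, for all $T>\max\tau_j$ and all $a,\delta>0$, some smooth solution satisfies*
$$\|U(0)\|_{s,p}\le a,\qquad \|U(T)\|_{s,p}\ge c\,a\,e^{\gamma_pT},\qquad \sup_{t\le T}\|U(t)\|_{C^{s-1}}\le\delta .$$

*Consequently, every nondegenerate system satisfies*
$$\boxed{\ \omega_{s,p}=\max\{\alpha,\gamma_p\}\ }$$
*and is exponentially stable in $W^{s,p}$ if and only if $\alpha<0$ and $\rho_p(R)<1$. If $\rho_p(R)>1$, arbitrarily small data become arbitrarily large in $W^{s,p}$.*

Some nonlinearity is needed in (b), since a linear system with $\rho_0(K)<1<\rho_2(K)$ is stable. I do not know whether the exceptional set of matrices can be removed.

**Corollary 2 (robust linear stability is not enough).** *Fix distinct $\lambda_1,\dots,\lambda_6>0$. There is a nonempty open set of matrices $K$ with $\rho_0(K)<1$ such that, for almost every $K$ in this set, the Burgers system*
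$$\partial_tu_j+(\lambda_j+u_j)\partial_xu_j=0,\qquad u(t,0)=Ku(t,1)$$
*is Lyapunov unstable in every $H^s$, $s\ge2$.*

The instability affects the highest derivatives. If derivatives may be lost, the linearization principle always holds.

**Theorem 3.** *If the linearization of (1) is exponentially stable in $L^2$, there are $s,C,\nu>0$ such that all data small in $C^s$ have global solutions with $\|U(t)\|_{C^1}\le Ce^{-\nu t}\|U(0)\|_{C^s}$.*

For integral action, take a plant with boundary condition $u^{\rm in}=G_0(u^{\rm out},v)$ and output $y=H_0(u^{\rm out},v)$. Normalize the desired steady state to $u=0$, $v=0$, $y=0$. Let $\Pi(\mu)$ be the transfer function of the linearized plant. Close the loop by $v=K_Iz$, $\dot z=y$.

**Corollary 4 (all stabilizing integral gains).** *Suppose the open-loop plant has $\alpha<0$ and $\rho_p(R)<1$. This holds if it is nondegenerate and exponentially stable in $W^{s,p}$. For $p=2$ it also holds under [1, Assumption 2]. Then the nonlinear closed loop is exponentially stable in $W^{s,p}$ if and only if*
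$$\det(\mu I-\Pi(\mu)K_I)\ne0\quad\text{for }\operatorname{Re}\mu\ge0 .$$
*In that case $y(t)\to0$ exponentially. If $\Pi(0)K_0$ is Hurwitz, the condition holds for $K_I=kK_0$ and all small $k>0$.*

For the transport example of [1], this gives the optimal range $0<k<\pi/2$ of [7], in place of $0<k<e^{-1/2}$.

### 1.4 Method

The main work is Theorem 1(b). A small solution slightly changes the travel times of the characteristics, and this decides which short wave packets meet at the boundary. We find a finite pattern of meetings that produces the rate $\gamma_p$ (§4). We then construct, one length scale at a time, a true solution whose characteristics follow this pattern (§§5–6).

Several ingredients have precedents. The normal form in §2 is of the type used in [9,10]. The separation argument in §4 comes from robust control [12]. Algebraic independence is used in [3] to keep characteristics apart, whereas we must also make them recombine. The abelian structure at each scale is the mechanism of Thurston's stability theorem [13].

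## 2. Two estimates

**Lemma 5.** *Let $\mu_j(t,x)$ be $C^1$-close to $\lambda_j(x)$ on $[0,T]\times[0,1]$. Suppose*
$$|\partial_tw_j+\mu_j\partial_xw_j|\le M|w|+|f|,\qquad |w^{\rm in}|+|\dot\zeta|\le M(|w^{\rm out}|+|\zeta|)+|b| .$$
*Then, for $1\le q\le\infty$,*
$$\sup_{t\le T}\big(\|w(t)\|_{L^q}+|\zeta(t)|\big)+\|w^{\rm out}\|_{L^q(0,T)}\le C_{T,M,q}\big(\|w(0)\|_{L^q}+|\zeta(0)|+\|f\|_{L^q}+\|b\|_{L^q}\big).$$

*Proof.* For $q<\infty$, differentiate $|\zeta|^q+\sum_j\int e^{M'\theta_j}|w_j|^q\,dx$. For large $M'$, the outgoing flux absorbs the other terms in $|w^{\rm out}|^q$, and Gronwall's lemma applies. For $q=\infty$, integrate along characteristics over time steps shorter than $\min\tau_j/2$. ∎

Let $Q_{ii}=0$ and $Q_{ij}=\lambda_jB_{ij}/(\lambda_i-\lambda_j)$ for $i\ne j$. For a smooth solution of (1), put
$$m(t)=\|U(t)\|_{C^{s-1}},\qquad w=L(x,u)\partial_t^su+Q(x)\partial_t^{s-1}u .$$
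Define $f$, $b$, $f^0$ by
$$\partial_tw_j+\lambda_j(x,u)\partial_xw_j=B_{jj}w_j+f_j,\qquad w^{\rm in}=Kw^{\rm out}+b,\qquad w=(-\Lambda)^s\partial_x^su+f^0.\tag{2}$$

**Lemma 6.**

(i) *If $m$ is small, then $|f|+|f^0|\le Cm(1+|w|)$ and $|b|\le Cm(1+|w^{\rm out}|)$.*

(ii) *If $\|U\|_{C^1}$ is small, then $|f|+|f^0|+|b|\le C(\|U\|_{C^1}\|U\|_{C^s}+m)$.*

*Proof.* Differentiate the PDE $s$ times in $t$ and multiply by $L$. The derivatives of order $s+1$ form the transport operator in (2). The terms linear in derivatives of order $s$, with coefficients frozen at $u=0$, add up to
$$(B+Q-\Lambda Q\Lambda^{-1})\partial_t^su=\operatorname{diag}(B_{jj})\,\partial_t^su .$$
At the boundary, $z^{(l)}$ involves only derivatives of $u^{\rm out}$ of order less than $l$.

Use the PDE to convert all remaining derivatives into $x$-derivatives. Up to a constant, each error term is then bounded by one of the following:

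* $m$;
* $\|U\|_{C^0}|\partial_x^su|$;
* a product $\prod|\partial_x^{a_i}u|$ of at least two factors, with $a_i\ge1$ and $\sum a_i\le s+1$.

At most one factor has order $s$. This gives (i), after absorbing the small multiples of $|\partial_x^su|$ and $|w^{\rm in}|$. Since $\sum(a_i-1)\le s-1$, interpolation between $C^1$ and $C^s$ gives (ii). ∎

## 3. Proof of Theorem 1(a)

**Damping estimate.** Let $\gamma_p<\gamma'<\gamma''<\gamma$. Choose a positive diagonal $D$ with $\|DR_{\gamma'}D^{-1}\|_p<1$, and set
$$\mathcal E=\sum_jD_{jj}^p\int_0^1e^{p\gamma'(\theta_j-\tau_j)}\Big|\frac{w_j}{E_j}\Big|^p\frac{dx}{|\lambda_j(x)|}.$$
If $f=b=0$ and the speeds are $\lambda_j(x)$, then
$$\dot{\mathcal E}=p\gamma'\mathcal E+|DR_{\gamma'}w^{\rm out}|_p^p-|Dw^{\rm out}|_p^p .$$
In general, Lemma 6(i) and Young's inequality give $\dot{\mathcal E}\le p\gamma''\mathcal E+Cm^p$ while $m$ is small. Hence, while $m$ is small,
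$$\|U(t)\|_{s,p}\le C_\gamma e^{\gamma t}\Big(\|U(0)\|_{s,p}+\sup_{r\le t}e^{-\gamma r}m(r)\Big),\tag{3}$$
with $C_\gamma$ independent of $t$.

If $\omega_{s,p}<-\nu<0$, choose $T$ with $N(T)<e^{-\nu T}$ and iterate, using (W) and (3) at intermediate times. This gives exponential stability with rate $\nu$. The converse is immediate.

**The linear semigroup.** Let $\mathcal A$ generate the linearized flow in $L^p$. It has compact resolvent. The space $\mathcal D=D(\mathcal A^s)$ consists of the $W^{s,p}$ states satisfying the linear compatibility conditions up to order $s-1$. By scaling and density, (3) holds for all linear solutions in $\mathcal D$.

By Arzelà–Ascoli, the map $V\mapsto e^{\,\cdot\,\mathcal A}V$ is compact from $\mathcal D$ into $C([0,t];C^{s-1})$. By (3), the image under $e^{t\mathcal A}$ of the unit ball of $\mathcal D$ is therefore covered by finitely many sets of diameter at most $3C_\gamma e^{\gamma t}$. Nussbaum's formula [14] expresses the essential spectral radius as the growth rate of this measure of noncompactness. So the essential growth bound is at most $\gamma_p$.

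The growth bound of a semigroup is the maximum of its spectral bound and its essential growth bound. Moreover, the spectrum is finite in each closed half-plane strictly to the right of the latter [15, Corollary IV.2.11]. Thus
$$\|e^{t\mathcal A}\|_{\mathcal D\to\mathcal D}\le Ce^{\gamma t}\quad\text{for }\gamma>\max\{\alpha,\gamma_p\},\tag{4}$$
and only finitely many eigenvalues have real part at least $\gamma$ when $\gamma>\gamma_p$.

**Upper bound.** Fix $T$, and take solutions of (1) with $a_k=\|U^k(0)\|_{s,p}\to0$. By (W) and (3), $U^k/a_k$ is bounded in $L^\infty(0,T;W^{s,p})$, and its time derivative is uniformly bounded. A subsequence converges in $C([0,T];C^{s-1})$.

The equations and compatibility conditions pass to the limit. The limit is therefore $e^{t\mathcal A}V_0$, with $V_0\in\mathcal D$ and $\|V_0\|_{s,p}\le1$. Now (3) and (4) give $N(T)\le Ce^{\gamma T}$ for each $\gamma>\max\{\alpha,\gamma_p\}$, with $C$ independent of $T$.

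**Lower bound.** Let $V$ be the real or imaginary part of an eigensolution $e^{\mu t}V_\mu$. For small $a$, prescribe $z(0)$ and the Taylor series of $u^{\rm out}$ at $t=0$ to be those of $aV$. The boundary equations determine the Taylor series of $z$ and $u^{\rm in}$. Since $A$ is invertible, the PDE then determines the Taylor series of $u(0,\cdot)$ at both endpoints.

Each coefficient agrees with that of $aV(0)$ up to $O(a^2)$. Borel's lemma gives compatible smooth data equal to $aV(0)+O(a^2)$ in $C^s$. As above, the corresponding solutions divided by $a$ converge to $V$. Using both parts of the eigensolution, we obtain $N(T)\ge c\,e^{T\operatorname{Re}\mu}$. ∎

## 4. A finite model of extremal growth

In §§4–7 the system is nondegenerate, and $\gamma=\gamma_p$ is finite.

Draw an arc $j\to i$ when $R_{ij}\ne0$. Ordering the strongly connected components makes $R_\gamma$ block triangular, and diagonal scaling makes the off-diagonal blocks arbitrarily small. So there is a component $J$ whose block $S=(R_\gamma)_{J\times J}$ satisfies $\rho_p(S)=1$.

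The infimum defining $\rho_p(S)$ is attained. Indeed, a bound on $DSD^{-1}$ bounds $D_{ii}/D_{jj}$ along arcs, and hence for all $i,j\in J$. Also, every row of $S$ has a nonzero entry.

**Lemma 7.** *For every $\eta>0$ there are a finite set $\Omega$, a map $y:\Omega\to\mathbb R^J$, and permutations $(\pi_j)_{j\in J}$ of $\Omega$ such that*
$$\sum_{\iota\in\Omega}|y(\iota)|_p^p=1,\qquad \sum_{j\in J}\sum_{\iota\in\Omega}\big|y_j(\pi_j\iota)-(Sy(\iota))_j\big|^p\le\eta .\tag{5}$$

*Proof.* Let $\mathcal C$ be the convex hull of the vectors $(|(Sy)_j|^p-|y_j|^p)_{j\in J}$ with $|y|_p=1$. It is compact.

Suppose $\mathcal C$ missed $[0,\infty)^J$. Then some linear form with nonnegative coefficients would be strictly negative on $\mathcal C$. After a small perturbation its coefficients would be positive, which gives $\rho_p(S)<1$.

So $\mathcal C$ contains some $\xi\ge0$. An optimal $D$ gives $\sum D_{jj}^p\xi_j\le0$, whence $\xi=0$. Thus there are vectors $y^1,\dots,y^r$, not all zero, with
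$$c_j:=\sum_{a=1}^r|y^a_j|^p=\sum_{a=1}^r|(Sy^a)_j|^p\qquad(j\in J).$$

We now turn this equality of moments into approximate equality of distributions. Put
$$\Omega=\{1,\dots,r\}\times\{1,\dots,M\}\times\{\pm\},\qquad y(a,l,\pm)=\pm\, l^{-1/p}y^a .$$
Then $\sum|y(\iota)|_p^p$ grows like $\log M$.

Fix $j$, and list the numbers $l^{-1/p}|y_j^a|$ as $t_1\ge\dots\ge t_{rM}$. Exactly $\sum_a\min\{M,\lfloor |y^a_j|^pt^{-p}\rfloor\}$ of them are at least $t>0$. Consequently
$$t_i^p\le \frac{c_j}{i}\quad\text{for all }i,\qquad t_i^p\ge\frac{c_j}{i+r}\quad\text{for }i\le M-r .$$
The numbers $l^{-1/p}|(Sy^a)_j|$ obey the same bounds. So the $p$-th power of the $\ell^p$ distance between the two sorted lists is at most
$$c_j\sum_{i\ge1}\big(i^{-1/p}-(i+r)^{-1/p}\big)^p+c_j\sum_{M-r<i\le rM}i^{-1},$$
which is bounded in $M$. Let $\pi_j$ match the two lists, respecting signs. Normalize $y$ and take $M$ large. ∎

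## 5. Controlling the travel times

### 5.1 Conventions

Fix $T>\max\tau_j$, a free ultrafilter on $\mathbb N$, and the sequence $\varepsilon=(1/k)_{k\ge1}$. Solutions, times and lengths will be sequences indexed by $k$, and we suppress the index. Limits, inequalities, $o(\cdot)$ and $O(\cdot)$ refer to the ultrafilter. Finite sets and implied constants do not depend on $k$.

The ultrafilter only replaces repeated extraction of subsequences. In particular, a sequence that is not $o(h)$ has absolute value at least $ch$ for some constant $c>0$.

A **scale** is a sequence $h$ with $\varepsilon^M\le h\le\varepsilon$ for some $M$. A **background** is a sequence $U$ of solutions on $[0,T]$ with data $(\varphi,0)$, where $\varphi\in C_c^\infty((0,1))$ and $\|\varphi\|_{C^s}=O(\varepsilon)$. Such data are compatible.

For a background, let $g_j(t)$ be the exit time of the $j$-characteristic entering at time $t$. The equation $dt/dx=1/\lambda_j(x,u)$ and (W) give
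$$g_j(t)=t+\tau_j+O(\varepsilon),\qquad g_j'(t)=1+O(\varepsilon).\tag{6}$$

Choose a coset $\Theta\subset\mathbb R$ of the countable group $\sum\mathbb Z\tau_j$ containing neither $0$ nor $T$. Let $X_h$ be the set of sequences with limit in $\Theta\cap(0,T)$, modulo $o(h)$. For $v\in X_h$, write $t_v$ for a representative and $\bar v$ for its limit.

Call a pair $(v,j)$ **initial** if $\bar v<\tau_j$, and **final** if $\bar v>T-\tau_j$. By (6), $g_j$ induces a bijection from the $v$ with $(v,j)$ nonfinal onto the $v$ with $(v,j)$ noninitial.

Given finitely supported values $\xi_j(v)$ on the initial pairs, define $Y=Y[\xi]:X_h\to\mathbb R^n$ by
$$Y_j(v)=\xi_j(v)\ \text{ for initial pairs},\qquad Y_j(g_jv)=(RY(v))_j\ \text{ for nonfinal pairs}.\tag{7}$$
The recursion has depth at most $T/\min\tau_j$, so $Y$ is finitely supported.

For an initial pair, let $x_{v,j}$ be the position at time $0$ of the $j$-characteristic exiting at time $t_v$. For $\Psi\in C_c^\infty(\mathbb R)$, define the wave packets
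$$P[\xi,\Psi]_j(x)=E_j(x)\sum_v\xi_j(v)\,\Psi\Big(\frac{\theta_j(x_{v,j})-\theta_j(x)}h\Big).$$
They are compactly supported in $(0,1)$. We always take the support of $\Psi$ so close to $0$ that packets attached to the finitely many classes under consideration are disjoint.

**Lemma 8.** *Let $\tilde U$ be a sequence of solutions with $\|\tilde U\|_{C^1}=o(1)$ and $\|\tilde U-U\|_{C^0}=o(h)$, uniformly on $[0,T]$. Let $w^\circ$ solve*
$$\partial_tw^\circ_j+\lambda_j(x,\tilde u)\partial_xw^\circ_j=B_{jj}w^\circ_j,\qquad (w^\circ)^{\rm in}=K(w^\circ)^{\rm out},\qquad w^\circ(0)=P[\xi,\Psi].$$
*Then*
$$(w^\circ)^{\rm out}(t)=\sum_vY[\xi](v)\,\Psi\Big(\frac{t-t_v}h\Big)+o(1)$$
*uniformly in $t$, with the error supported on a set of measure $O(h)$.*

*Proof.* Along a $j$-characteristic, $w^\circ_j/E_j$ is constant up to a factor $1+o(1)$. By Gronwall's lemma, the characteristics of $\tilde U$ are within $o(h)$ of those of $U$.

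The maps $\tilde g_j$ have derivative $1+o(1)$. So do the maps sending $\tau_j-\theta_j(x)$ to the exit time of the characteristic from $(0,x)$. In the rescaled variables of the packets, all these maps therefore tend to the identity on bounded sets. Induction on the number of reflections gives (7). ∎

### 5.2 Independent perturbations of the travel times

Initial data cannot prescribe all later travel times. They can, however, make the changes in these times rationally independent, and that will be enough.

**Lemma 9.** *Let $U$ be a background and $h$ a scale. Take finitely many distinct nonfinal pairs $e=(v,j)\in X_h\times J$. There are $\mathbb Q$-linearly independent real numbers $d_e$ with the following property. For every sequence $0<a\le\varepsilon h^s$, there is a background $\tilde U$ with $\|\tilde U-U\|_{C^0}=O(a)$ and*
$$\tilde g_j(t)-g_j(t)=a\,(d_e+o(1))\quad\text{whenever }e=(v,j)\text{ and }t\text{ represents }v .$$

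*Proof.* Add $aP[\xi,\Psi]$ to $u(0)$, where $\Psi(0)=1$ and $\xi$ is chosen in Step 3. The added $C^s$ norm is $O(ah^{-s})=O(\varepsilon)$, so the new solution $\tilde U$ is a background.

*Step 1: the difference of the solutions.* Put $w=a^{-1}L(x,\tilde u)(\tilde u-u)$ and $\zeta=a^{-1}(\tilde z-z)$. Subtracting the equations gives
$$\partial_tw_j+\lambda_j(x,\tilde u)\partial_xw_j=(Bw)_j+O(\varepsilon|w|),$$
$$w^{\rm in}=Kw^{\rm out}+O(\varepsilon|w^{\rm out}|+|\zeta|),\qquad \dot\zeta=O(|w^{\rm out}|+|\zeta|).$$
Lemma 5 with $q=\infty$ gives $w,\zeta=O(1)$. With $q=1$, it shows that $\zeta$, $\sup_t\|w(t)\|_{L^1}$ and the $L^1$ norms of the traces of $w$ are all $O(h)$.

Let $\Gamma$ be a $j$-characteristic of $\tilde U$, and let $i\ne j$. As in [16], integrate
$$\partial_t|w_i|+\partial_x\big(\lambda_i(x,\tilde u)|w_i|\big)=O(|w|)$$
over the part of $[0,T]\times[0,1]$ on one side of $\Gamma$. Since $|\lambda_i-\lambda_j|$ is bounded below,
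$$\int_\Gamma|w_i|\,dt=O(h)\quad\text{uniformly in }\Gamma .\tag{8}$$
Integration along characteristics, through a bounded number of reflections, now gives $w-w^\circ=o(1)$ uniformly.

Since $a=o(h)$, Lemma 8 applies. Along the $j$-characteristic of $\tilde U$ entering at a time representing $v$, we obtain
$$w_j=E_j(x)\,Y_j(g_jv)+o(1).\tag{9}$$

*Step 2: the travel time.* Parametrize this characteristic as $\tilde t(x)$. Let $t(x)$ be the characteristic of $U$ with the same entry time. Then
$$\frac{d}{dx}(\tilde t-t)=a\,\nabla_u(1/\lambda_j)(x,0)\cdot w(\tilde t,x)+O(\varepsilon)\big(a+|\tilde t-t|\big).$$
By (8) and (9), the asserted expansion holds with $d_e=\kappa_j\,Y[\xi]_j(g_jv)$.

*Step 3: independence.* Regard the $Y_j(v)$, for $(v,j)\in X_h\times J$, as polynomials in the variables $\xi$ and the nonzero entries of $R$. We claim that these polynomials are linearly independent over $\mathbb R$.

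For each $j\in J$, choose $\phi(j)\in J$ with $R_{j\phi(j)}\ne0$. Keep the variables $r_j=R_{j\phi(j)}$, and set all other entries to zero. Running (7) backwards turns $Y_j(v)$ into a single monomial
$$r_{j_0}\cdots r_{j_{l-1}}\,\xi_{j_l}(v_l),\qquad (v_0,j_0)=(v,j),\quad j_{i+1}=\phi(j_i),\quad v_{i+1}=g_{j_i}^{-1}v_i .$$
The monomial determines $(v_l,j_l)$ and the multiset $\mathcal M=\{j_0,\dots,j_{l-1}\}$. The multiset identity $\mathcal M+\{j_l\}=\{j_0\}+\phi(\mathcal M)$ then determines $j_0$, hence all the $j_i$, and hence $v$. Distinct pairs thus give distinct monomials, which proves the claim.

Suppose a rational combination of the $d_e$ vanishes for all $\xi$. The coefficient of each variable $\xi_j(v)$ is a polynomial over $\mathbb Q(\kappa_1,\dots,\kappa_n)$ that vanishes at the entries of $R$. By nondegeneracy it is the zero polynomial. The claim and $\kappa_j\ne0$ show that the combination is trivial.

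The $d_e$ depend on finitely many variables $\xi_j(v)$. Choose these outside the resulting countable union of hyperplanes. ∎

## 6. Realizing the finite model

Fix $\eta>0$, and take $\Omega,y,\pi_j$ from Lemma 7. Let $\tau_*=\min\tau_j$.

The set $\Theta/\tau_*\mathbb Z$ is a coset of a finitely generated abelian group. It therefore contains a finite nonempty set $\mathcal F$, for instance a large box, with $|(\mathcal F+\tau_j)\triangle\mathcal F|\le\eta|\mathcal F|$ for all $j$. Let $V_0$ be the set of points of $\Theta\cap(0,T)$ that project into $\mathcal F$. Then:

* Each interval $(0,\tau_j)$ and $(T-\tau_j,T)$ contains between $|\mathcal F|$ and $C|\mathcal F|$ points of $V_0$, with $C$ independent of $T$ and $\eta$.
* $|V_0|\le C_T|\mathcal F|$.
* At most $C_T\eta|\mathcal F|$ pairs $t,\,t+\tau_j\in(0,T)$ have exactly one member in $V_0$.

A **configuration** $(U,h,V,\Phi)$ consists of a background, a scale, a finite set $V\subset X_h$, and a map $\Phi:V\to\operatorname{Sym}(\Omega)$. We require that $v\mapsto\bar v$ map $V$ onto $V_0$, with all fibres of equal size.

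An **edge** is a pair $e=(v,j)\in V\times J$ with $\bar v+\tau_j\in V_0$. It is **lost** if $g_jv\notin V$. Otherwise its **holonomy** is
$$\sigma_e=\Phi(g_jv)^{-1}\pi_j\,\Phi(v).$$
A non-lost edge is **good** if $\sigma_e=\mathrm{id}$, and **bad** otherwise. The **density** of a set of edges is its cardinality divided by $|V|$.

**Proposition 10.** *There is a configuration in which the lost and bad edges have total density at most $\eta$.*

*Proof.* We describe how to refine a configuration, and then use refinements to remove a fixed proportion of the bad edges.

**Refinement.** Let $(U,h,V,\Phi)$ be a configuration, let $\varepsilon h\le h'\le h$, and let $\eta'>0$. For each non-lost edge, put
$$\delta_e=g_j(t_v)-t_{g_jv}=o(h).$$
Let $Z$ be the abelian group generated by the sequences $\delta_e$, modulo $o(h')$. It is finitely generated. Choose a finite nonempty $Z_0\subset Z$ with $|(Z_0+\delta_e)\setminus Z_0|\le\eta'|Z_0|$ for all $e$.

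Given a homomorphism $\chi:Z\to\operatorname{Sym}(\Omega)$, define
$$V'=\{t_v+\zeta: v\in V,\ \zeta\in Z_0\}\subset X_{h'},\qquad \Phi'(t_v+\zeta)=\Phi(v)\chi(\zeta).$$
These $|V||Z_0|$ classes are distinct, so $(U,h',V',\Phi')$ is a configuration. Since $\zeta=o(h)$, (6) gives
$$g_j(t_v+\zeta)=t_{g_jv}+\zeta+\delta_e+o(h').$$
Hence the density of lost edges increases by at most $n\eta'$. Every non-lost edge of $V'$ lies above a non-lost edge $e$ of $V$, and its holonomy is
$$\chi(\zeta)^{-1}\chi(\delta_e)^{-1}\sigma_e\,\chi(\zeta).\tag{10}$$

**Improvement.** Start from a configuration $(U,h,V,\Phi)$. Lemma 9, applied to its non-lost edges, provides numbers $d_e$.

First refine finitely many times, with $\chi$ trivial and the scale multiplied by $\varepsilon$ each time. Because $h\ge\varepsilon^M$, we reach a configuration $(U,h_1,V_1,\Phi_1)$ with $h_1\le\varepsilon h^s$. Each non-lost edge $e_1$ has the same holonomy as the edge $e$ of $V$ below it. In particular, the density of bad edges has not increased.

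Next put
$$\Delta=\max\{\varepsilon h_1,\ \max_{e_1}|\delta_{e_1}|\}=o(h_1),\qquad a=\sqrt{\Delta h_1}.$$
Then $\Delta=o(a)$, $a=o(h_1)$ and $a\ge\varepsilon h_1$. Replace $U$ by the background $\tilde U$ that Lemma 9 gives for this $a$.

Since $a=o(h_1)$, the induced maps on $X_{h_1}$ do not change. So $(\tilde U,h_1,V_1,\Phi_1)$ has the same lost edges and holonomies. Its defects are now
$$\tilde\delta_{e_1}=a\,d_e+o(a).$$

Finally, refine once more with $h'=a$. By rational independence, $Z$ is *free* abelian on those $ad_e$ that occur. If there are bad edges, let $\sigma$ be the most frequent holonomy among the bad edges of $V_1$. Define $\chi$, with values in the cyclic group $\langle\sigma\rangle$, by
$$\chi(ad_e)=\sigma\ \text{ if }\sigma_e=\sigma,\qquad \chi(ad_e)=\mathrm{id}\ \text{ otherwise}.$$
By (10), every non-lost lift of a good edge is good. So is every non-lost lift of an edge with holonomy $\sigma$. The density of bad edges has thus been multiplied by at most $1-1/|\Omega|!$. By choosing the parameters $\eta'$ small, we make the total increase in the density of lost edges as small as we wish.

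**Iteration.** Begin with $U=0$, $h=\varepsilon$, $V=V_0$ and $\Phi=\mathrm{id}$. No edge is lost, and the bad edges have density at most $n$. A finite number of improvements, depending only on $n$, $|\Omega|$ and $\eta$, brings that density below $\eta/2$. We allow a total lost density of $\eta/2$ over these steps. ∎

## 7. Proof of Theorem 1(b)

In this section, $c$ and $C$ do not depend on $T$ or $\eta$, and $C_T$ does not depend on $\eta$.

**Growth in the discrete system.** Take the configuration of Proposition 10, and put $\mathsf N=|\mathcal F||V|/|V_0|$. For $\iota\in\Omega$, define $Y^\iota:X_h\to\mathbb R^J$ by
$$Y^\iota(v)=e^{\gamma\bar v}\,y(\Phi(v)\iota)\ \text{ for }v\in V,\qquad Y^\iota(v)=0\ \text{ otherwise}.$$
Write $R_J=R_{J\times J}$. At a nonfinal pair with $j\in J$, consider the residual $Y^\iota_j(g_jv)-(R_JY^\iota(v))_j$. On a good edge it equals
$$e^{\gamma(\bar v+\tau_j)}\big[y_j(\pi_j\iota')-(Sy(\iota'))_j\big],\qquad \iota'=\Phi(v)\iota .$$
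By (5), the sum over $\iota$ of its absolute $p$-th powers is at most $C_T\eta$.

Any other pair contributes at most $C_T$, and contributes only if $v\in V$ or $g_jv\in V$. There are at most $C_T\eta\mathsf N$ such pairs, because each is of one of three kinds:

* a lost or bad edge;
* a pair with exactly one of $\bar v,\ \bar v+\tau_j$ in $V_0$;
* a pair with both in $V_0$, but with $v\notin V$ and $g_jv\in V$.

The third kind is exactly as numerous as the lost edges, since $g_j$ is bijective and the fibres have equal size. So the absolute $p$-th powers of all residuals sum to at most $C_T\eta\mathsf N$.

Let $\xi^\iota$ be the initial values of $Y^\iota$, extended by zero outside $J$. A path that leaves the component $J$ never returns. Hence the $J$-components of $Y[\xi^\iota]$ obey (7) with $R_J$ in place of $R$. Since the recursion has bounded depth,
$$\sum_\iota\big\|Y[\xi^\iota]_J-Y^\iota\big\|_{\ell^p}^p\le C_T\eta\mathsf N .$$
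The counting properties of $V_0$, together with (5), give
$$\sum_\iota\|\xi^\iota\|^p_{\ell^p}\le C\mathsf N,\qquad \sum_\iota\sum_{\substack{(v,j)\text{ final}\\ j\in J}}|(R_JY^\iota(v))_j|^p\ge c\,e^{p\gamma T}(1-\eta^{1/p})^p\,\mathsf N .$$
Choose $\eta$ small in terms of $T$. Selecting a suitable $\iota$ and normalizing, we obtain $\xi$ with
$$\|\xi\|_{\ell^p}=1,\qquad \sum_{(v,j)\text{ final}}|(RY[\xi](v))_j|^p\ge c\,e^{p\gamma T}.\tag{11}$$

**Growth in the PDE.** Fix a constant $a>0$. Choose $\Psi$ with small support and $\|\Psi^{(s)}\|_{L^p}=1$. Let $\tilde U$ solve (1) with
$$\tilde u(0)=u(0)+a\,h^{s-1/p}P[\xi,\Psi],\qquad \tilde z(0)=0 .$$
Then $\|\tilde U(0)\|_{s,p}\le Ca+o(1)$. By (W), and by Lemma 5 applied to the difference of the two solutions,
$$\|\tilde U\|_{C^{s-1}}=O(\varepsilon+h^{1-1/p})=o(1),\qquad \|\tilde U-U\|_{C^0}=O(h^{s-1/p})=o(h),$$
uniformly on $[0,T]$.

Let $w$ be the variable in (2) associated with $\tilde U$. Since $\lambda_j\theta_j'=1$, Lemma 6(i) gives
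$$w(0)=a\,h^{-1/p}P[\xi,\Psi^{(s)}]+o(1)\quad\text{in }L^p .$$
By Lemmas 5 and 6(i), $w$ and its traces are bounded in $L^p$. Therefore $f$ and $b$ are $o(1)$ in $L^p$. A second use of Lemma 5 gives
$$w(T)=a\,h^{-1/p}w^\circ(T)+o(1)\quad\text{in }L^p,$$
where $w^\circ$ is the solution of Lemma 8 with profile $\Psi^{(s)}$.

For every final pair $(v,j)$, the packet entering near time $t_v$ is still inside the interval at time $T$. Its amplitude is $E_j(x)(RY[\xi](v))_j+o(1)$, and distinct packets of the same family are disjoint. So (11) gives $\|w(T)\|_{L^p}\ge c\,a\,e^{\gamma T}-o(1)$.

By Lemma 6(i), the same lower bound holds for $\|\tilde U(T)\|_{s,p}$, with a smaller $c$. Divide $a$ by a fixed constant and choose one index $k$ for which all the errors are small enough. This proves Theorem 1. ∎

## 8. Proofs of the remaining results

### Proof of Corollary 2

The existence of $6\times6$ matrices with $\rho_0<\rho_2$ is known [2]. Here is an explicit one.

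Let $a_1,\dots,a_6\in\mathbb R^3$ be unit vectors along the six long diagonals of a regular icosahedron, with indices taken modulo 6. They satisfy $\sum a_ia_i^\top=2I$ and $(a_i\cdot a_j)^2=1/5$ for $i\ne j$. The matrices $a_ia_i^\top$ have an invertible Gram matrix, so they form a basis of the symmetric $3\times3$ matrices. Put
$$(K_*)_{ij}=\tfrac12\,a_{i+1}\cdot a_j .$$
This is a partial isometry. It preserves the norm exactly of the vectors $y^f=(a_j\cdot f)_j$ with $f\in\mathbb C^3$, and $(K_*y^f)_i=a_{i+1}\cdot f$.

Suppose $\rho_0(K_*)=1$. Then some $\operatorname{diag}(e^{i\vartheta_j})K_*$ has a unimodular eigenvalue. Its eigenvector is some $y^f\ne0$ with all $|a_i\cdot f|$ equal. By the basis property, $\operatorname{Re}(ff^*)$ is a positive multiple of $I_3$. This is impossible, since its rank is at most two. So $\rho_0(K_*)<1$.

Take $1<r<1/\rho_0(K_*)$, and let $f$ run through the standard basis of $\mathbb R^3$. Every $K$ near $rK_*$ satisfies $\rho_0(K)<1$ and
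$$\sum_f|(Ky^f)_i|^2>1=\sum_f|y^f_i|^2\quad\text{for all }i .$$
Multiplying by $D_{ii}^2$ and summing shows that $\rho_2(K)>1$. Since $\kappa_j=-\lambda_j^{-2}\neq0$, Theorem 1(b) applies to almost every such $K$. ∎

### Proof of Theorem 3

Choose $\nu,T_0>0$ with $\|e^{T_0\mathcal A}\|_{L^2\to L^2}\le e^{-3\nu T_0}$. Choose $\beta>0$ with $\|R_\beta\|_\infty<1$, and then an integer $s\ge4+2\beta/\nu$. Write $n_r(t)=\|U(t)\|_{C^r}$ and $a=n_s(0)$.

While $n_1$ is small, integration of (2) along characteristics gives
$$\sup_t e^{-\beta t}\|w(t)\|_\infty\le C\Big(\|w(0)\|_\infty+\sup_te^{-\beta t}\big(\|f(t)\|_\infty+|b(t)|\big)\Big).$$
The constant does not depend on the time interval, because each weighted reflection is a strict contraction.

By Lemma 6(ii) and interpolation, the errors $f,f^0,b$ are at most $\eta n_s+C_\eta n_0$, where $\eta$ is as small as we wish if $n_1$ is small enough. Absorbing the first term yields
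$$n_s(t)\le Ce^{\beta t}\big(a+\sup_{r\le t}n_0(r)\big).\tag{12}$$

Assume that $n_1(t)\le Mae^{-\nu t}$ on some interval, with $M\ge1$ and $M^2a$ small. Then (12) gives $n_s(t)\le CMae^{\beta t}$.

The solution satisfies the linearized system with errors $O(n_1^2)$. Compare it with the linear flow on successive intervals of length $T_0$, using Lemma 5, which extends to $L^2$ linear solutions by density. This gives
$$\|U(t)\|_{L^2}\le C(a+M^2a^2)e^{-2\nu t}\le Cae^{-2\nu t}.$$
By the embedding $H^2\subset C^1$, interpolation and the choice of $s$,
$$n_1(t)\le C\|U(t)\|_{L^2}^{1-2/s}\,n_s(t)^{2/s}\le CM^{2/s}ae^{-\nu t},$$
with $C$ independent of $M$. Fix $M$ so large that $CM^{2/s}\le M/2$. A continuity argument and (W) finish the proof. ∎

### Proof of Corollary 4

For a nondegenerate, exponentially stable plant, the hypotheses follow from Theorem 1.

Under [1, Assumption 2], the linearized plant is exponentially stable, so $\alpha<0$. Let $P_j$ be the diagonal weights in that assumption. The diagonal entries of its interior inequality, combined with its boundary inequality, give $\|DRD^{-1}\|_2<1$ for $D_{jj}^2=(P_j|\lambda_j|)(x_j^{\rm out})$.

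Adding the integrator does not change $R$, so $\gamma_p<0$ in closed loop. By Theorem 1(a), the closed loop is exponentially stable exactly when its spectral bound is negative. By the finiteness statement after (4), this means that it has no eigenvalue with $\operatorname{Re}\mu\ge0$.

Such a $\mu$ lies in the resolvent set of the open loop. It is therefore a closed-loop eigenvalue exactly when $\mu z=\Pi(\mu)K_Iz$ for some $z\ne0$. This proves the criterion. The output decays because $|y|\le C\|U\|_{C^0}$.

The last assertion is the usual low-gain argument [17]. Lemma 5 and open-loop exponential stability give a finite $L^p$ input–output gain, so $\Pi$ is bounded on $\operatorname{Re}\mu\ge0$. For $K_I=kK_0$, a root in this half-plane thus satisfies $\mu=O(k)$, and $\mu/k$ is an eigenvalue of $\Pi(\mu)K_0$. This matrix is Hurwitz for small $k$, which is a contradiction. ∎
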